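\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{corollary}[lem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bH}{\mathbb H}
\newcommand{\nf}{\mathfrak n}
\newcommand{\pg}{\mathfrak p}
\newcommand{\bs}{\backslash}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\tW}{\widetilde W}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
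\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\RT}{RT}
\DeclareMathOperator{\AT}{AT}

\begin{document}

\title[]{The asymptotics of the torsion in the homology of $\SL(3,\Z)$ for large weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the homology of the fixed group $\SL(3,\Z)$ when the highest weight of the coefficient module tends to infinity in a cone which avoids the self-dual weights. We prove an asymptotic formula for the order of the torsion in degree two, and we show that the torsion in all other degrees is of lower order. For the $m$-th symmetric power of $\Z^3$, the logarithm of the order is asymptotic to $\zeta(3)m^3/(288\pi^2)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma=\SL(3,\Z)$ and $S=\SL(3,\R)/\SO(3)$. Then $X=\Gamma\bs S$ is a non-compact orbifold of dimension five. For integers $a,b\ge0$ let $\tau$ be the irreducible representation of $\SL(3,\R)$ with highest weight $a\omega_1+b\omega_2$, acting on a real vector space $V$. Put
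\[
m=a+b,\qquad r=\dim V=\tfrac12(a+1)(b+1)(m+2).
\]
We call a lattice $M\subset V$ \emph{algebraic} if it is stable under the divided powers $E_{ij}^n/n!$ of the root vectors, that is, if it is a representation of the group scheme $\SL(3)$ over $\Z$. An example is $\Sym^m\Z^3$. We are interested in the size of the torsion subgroup of $H_j(\Gamma,M)$ as $m\to\infty$. We fix $\kappa>0$ and assume throughout that
\begin{equation}\label{cone}
|a-b|\ge\kappa m .
\end{equation}
Every ray of non-self-dual weights satisfies such a condition. Let $A=\max(a,b)+1$, $B=\min(a,b)+1$, and
\[
\mathcal C(a,b)=\frac{\zeta(3)}{1152\,\pi^2}\,B\,(4A^3+6A^2B-B^3).
\]
This number has order of magnitude $mr$. We prove the following.

\begin{theo}\label{main}
There is $\eta=\eta(\kappa)>0$ such that for all weights satisfying \eqref{cone} and all algebraic lattices $M\subset V$ we have, as $m\to\infty$,
\[
\log|H_2(\Gamma,M)_{\tors}|=\mathcal C(a,b)+O(m^{1-\eta}r).
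\]
For each fixed $j\ne2$ we have $\log|H_j(\Gamma,M)_{\tors}|=O(r\log m)$.
\end{theo}

\begin{corollary}
There is $\eta>0$ such that
\[
\log\big|H_2(\SL(3,\Z),\Sym^m\Z^3)_{\tors}\big|=\frac{\zeta(3)}{288\,\pi^2}\,m^3+O(m^{3-\eta}).
\]
\end{corollary}

By the universal coefficient theorem the same formulas hold for $H^3(\Gamma,M)_{\tors}$.

The idea of fixing the space and letting the weight grow is due to M\"uller \cite{Mu}. He showed that for a closed hyperbolic $3$-manifold the closed geodesics make a bounded contribution to the analytic torsion of the symmetric powers, so that the volume term dominates. Marshall and M\"uller \cite{MaM} deduced an asymptotic formula for the torsion in the cohomology of certain closed arithmetic $3$-manifolds. The analytic result was extended to other compact spaces by M\"uller and Pfaff \cite{MP1} and by Bismut, Ma and Zhang \cite{BMZ}. For certain cocompact subgroups of $\SL(3,\R)$ and $\SO(p,q)$, M\"uller and Pfaff \cite{MP2} obtained exponential growth in at least one degree, and they conjectured that it occurs in the middle degree alone.

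Less is known for non-compact quotients. The Reidemeister torsion of cusped hyperbolic $3$-manifolds was treated by Menal-Ferrer and Porti \cite{MFP}. For congruence subgroups of Bianchi groups, Pfaff and Raimbault \cite{PR} proved upper and lower bounds for the torsion in cohomology, with different constants. M\"uller and Rochon \cite{MR} proved exponential growth for hyperbolic manifolds of higher dimension. Matz and M\"uller \cite{MzM} defined an analytic torsion for congruence subgroups of $\SL(n,\Z)$ with a view to extending such results to higher $\Q$-rank. A recent account of this program is given in \cite{Be}.

Theorem \ref{main} establishes for $\SL(3,\Z)$ the behavior that was conjectured in \cite{MP2} for cocompact groups. We know of no earlier asymptotic formula of this kind, with growing weight, for a single degree in higher rank. Our method does not prove the cocompact conjecture, and it does not apply to self-dual weights.

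The main step is an analogue of M\"uller's theorem for $X$. Let $P$ be the chain complex of a contractible simplicial complex on which $\Gamma$ acts properly and cocompactly. Let $\RT(P,V)$ be the logarithm of the Reidemeister torsion of $P\otimes_\Gamma V$, taken with respect to an orthonormal basis of harmonic cycles (see \ref{complexes}).

\begin{theo}\label{rtorsion}
Under the assumption \eqref{cone} there is $\eta>0$ such that
\[
\RT(P,V)=\mathcal C(a,b)+O(m^{1-\eta}r).
\]
\end{theo}

We use M\"uller's idea in the heat kernel form of \cite{MP1,BMZ}. A large weight creates a spectral gap of size $m^2$, and this makes the torsion local. We cut $X$ where its injectivity radius is slightly larger than $m^{-1/2}$, and we double the compact piece. The gap persists on the double except near the fold. A semiclassical estimate shows that only $O(m^{-c}r)$ eigenvalues are small. These eigenvalues are then bounded from below by an integrality argument, applied to a complex of rank $O(r/m)$ which comes from the Tits building.

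To pass to Theorem \ref{main} we must bound the regulators of the Eisenstein cohomology, and it is here that we use Hecke operators. Following the strategy of Bergeron, \c Seng\"un and Venkatesh \cite{BSV}, we exhibit explicit classes of small height. They are generalized modular symbols in the sense of \cite{AB}.

Section \ref{prelim} contains the notation and some facts about lattices and complexes. The double is constructed in section \ref{double}. We count its small eigenvalues in section \ref{count}, and in sections \ref{analytic} and \ref{ltwo} we compute its analytic torsion up to their contribution. Theorem \ref{rtorsion} is proved in section \ref{proofrt}. Section \ref{regul} deals with the regulators, and section \ref{proofmain} completes the proof of Theorem \ref{main}.

\section{Preliminaries}\label{prelim}

\subsection{}
We always take $m$ large. An object is \emph{fixed} if it is independent of $\tau$ and $M$. Implied constants, and constants denoted $C,c>0$, may depend on $\kappa$ and on fixed objects. A quantity is \emph{negligible} if it is $O(m^{-n})$ for every $n$. Note that $m^2\ll r\ll m^3$.

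Let $G=\SL(3,\R)$, $K=\SO(3)$ and $U=\SU(3)$. Let $\pg$ be the space of real symmetric matrices of trace zero, with the trace form. This defines the metric of $S$. Choose an inner product on $V$ with $\tau(g^{\mathsf T})=\tau(g)^*$. For $x=gK$ put $|v|_x=|g^{-1}v|$. The norms at $x$ and $x'$ differ by a factor of at most $e^{Cm\,d(x,x')}$, and they define the same volume. The automorphism $g\mapsto g^{-\mathsf T}$ preserves $\Gamma$ and interchanges $V$ and $V^*$.

\subsection{}
A positive number is \emph{moderate} if it is at most $e^{O(m\log m)}$. A Euclidean lattice of rank $O(r)$ is moderate if its successive minima and their inverses are moderate. A linear map between the spans of two such lattices is moderate if its norm is moderate and it becomes integral after multiplication by a moderate integer. By Minkowski's theorem, a sublattice of rank $n$ of a moderate lattice has covolume at least $e^{-O(nm\log m)}$. The lattice points in the image of a moderate projection form a moderate lattice.

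From now on we scale the inner product so that $\covol(M)=1$.

\begin{lem}\label{unip}
The lattice $M$ is moderate. For $i\neq j$ put $E=\tau(E_{ij})$ and $F=E^*$. Then:
\begin{enumerate}
\item[1)] $\dim\ker E=O(r/m)$. The orthogonal projections onto $\ker E$ and $\ker F$, and the pseudo-inverse $E^+$, are moderate.
\item[2)] For a fixed integer $n\ne0$ we have $e^{nE}-1=E\varphi(E)$ with $\varphi(E)^{\pm1}$ moderate.
\item[3)] The torsion subgroup of $M/(e^E-1)M$ has order $e^{O(r\log m)}$.
\end{enumerate}
\end{lem}

\begin{proof}
The lattice $M$ is the orthogonal sum of its weight spaces. Scale for the moment so that a generator $v$ of its highest weight space has length one. Then $M$ and its dual lattice both contain the vectors $E_{21}^iE_{31}^jE_{32}^kv/(i!j!k!)$. These span $V$ and have length $e^{O(m)}$. So all successive minima lie between $e^{-Cm}$ and $e^{Cm}$, and the final rescaling is by a factor $e^{O(m)}$.

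By the branching rule for $\GL(2)\subset\GL(3)$ we have $\dim\ker E=(a+1)(b+1)$. On the vectors of weight $\mu$ in the $\mathfrak{sl}_2$-isotypic part of highest weight $n\le m$, the operator $EF$ acts by $(n+\mu)(n-\mu+2)/4$. The projection onto this isotypic part is a polynomial in the Casimir operator with denominator $\prod_{n'\ne n}(n-n')(n+n'+2)$. All these numbers, when nonzero, divide a fixed power of $(2m+2)!$. This gives 1). Since $E^{m+1}=0$, statement 2) follows from the power series of $(e^{nz}-1)/z$ and of its inverse.

For 3), filter $M$ by the eigenvalues of $[E,F]$. The graded group associated with the cokernel of $e^E-1$ is a quotient of $M/EM$ of the same rank. Hence the order in question is at most $|(M/EM)_{\tors}|$. This is at most the product of the nonzero eigenvalues of $EF$, which is $e^{O(r\log m)}$.
\end{proof}

\begin{lem}\label{finite}
Fix a finite subgroup $H\subset\Gamma$, a character $\chi\colon H\to\{\pm1\}$ and a point $x\in S^H$. Then the eigenlattice $M^{H,\chi}$, with the norm $|\cdot|_x$, satisfies $\log\covol(M^{H,\chi})=O(r\log m)$.
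\end{lem}

\begin{proof}
For a fixed Euclidean $H$-lattice $\sigma$, consider $\log\covol((M\otimes\sigma)^H)$. Up to $O(r)$, this is additive in $\sigma$ and depends only on $\sigma\otimes\Q$. By Artin's induction theorem we may therefore assume that $H=\langle\gamma\rangle\neq1$ is cyclic and $\chi=1$.

The eigenvalues of $\gamma$ are $1,\xi,\xi^{-1}$, where $\xi$ has the same order as $\gamma$. There is a nilpotent matrix $J$ of rank one over $\Z[\xi]$ with $\gamma J\gamma^{-1}=\xi J$. Let $L_j$ be the $\xi^j$-eigenlattice in $M\otimes\Z[\xi]$. The $L_j$ are moderate and orthogonal, and their sum has index $e^{O(r)}$. Thus $\sum_j\log\covol L_j=O(r)$. The map $\tau(J)\colon L_j\to L_{j+1}$ has norm $O(m)$, and its kernel and cokernel have rank $O(r/m)$. Bounding the covolume of the kernel from below, and completing the image by vectors of moderate length, we get
\[
\log\covol L_{j+1}\le\log\covol L_j+O(r\log m).
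\]
Since $j$ is a cyclic index, all these logarithms are $O(r\log m)$.
\end{proof}

\subsection{}\label{complexes}
For a finite chain complex $C$ of Euclidean spaces put
\[
\RT(C)=\sum_j(-1)^j\log{\det}'(\partial\colon C_{j+1}\to C_j),
\]
where $\det'$ is the product of the nonzero singular values. For a cochain complex we use the dual chain complex.

We call a bounded complex $P$ of $\Z\Gamma$-modules \emph{cellular} if each term is a finite sum of modules induced from characters $\chi\colon H\to\{\pm1\}$ of finite subgroups. Then $C(P,V)=P\otimes_\Gamma V$ is a sum of spaces $V^{H,\chi}$. We norm each of them by a fixed point of $S^H$, and we write $\RT(P,V)$ for the torsion of this complex. The image of $P\otimes_\Gamma M$ is a complex of moderate lattices. Let $H_j(P,M)$ be its homology, and let $R_j$ be the covolume of the free part in the space of harmonic cycles. The usual formula for the torsion of a complex of lattices \cite[\S2]{BV}, together with Lemma \ref{finite}, gives
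\begin{equation}\label{rtformula}
\RT(P,V)=\sum_j(-1)^j\big(\log|H_j(P,M)_{\tors}|-\log R_j\big)+O(r\log m).
\end{equation}

A fixed $\Q\Gamma$-linear map induces an operator with norm $e^{O(m)}$ and bounded denominator. So a homotopy equivalence over $\Q\Gamma$ changes $\log|H_j(P,M)_{\tors}|$ by $O(r)$ and $\log R_j$ by $O(mb_j)$, where $b_j$ is the Betti number. If all $b_j$ are $O(r/m)$, it changes $\RT(P,V)$ by $O(r\log m)$. In the same way, if $P\otimes\Q$ resolves $\Q$, then $\log|H_j(P,M)_{\tors}|=\log|H_j(\Gamma,M)_{\tors}|+O(r)$ for each fixed $j$.

\subsection{}\label{tame}
A linear map with singular values $s_i$ is \emph{tame} if $\sum_i\log^+(s_i/L)\ll r\log m$ for some moderate $L$. By Weyl's inequalities, tameness is preserved by sums and by composition with maps of moderate norm. A complex is tame if $\partial h\partial=\partial$ for some tame $h$. Then the pseudo-inverse $\partial^+=(\partial^+\partial)h(\partial\partial^+)$ is tame. Hence any $n$ nonzero singular values of $\partial$ satisfy
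\begin{equation}\label{tamesum}
\sum\log^+(1/s_i)\ll(nm+r)\log m .
\end{equation}

We say that $C$ is a \emph{retract} of $D$ if there are chain maps $f\colon C\to D$ and $g\colon D\to C$, and a homotopy $1-gf=\partial h+h\partial$, with $f,g,h$ of moderate norm. A retract of a tame complex is tame. Indeed, $\partial h_D\partial=\partial$ on $D$ implies $\partial(gh_Df+h)\partial=\partial$ on $C$.

\subsection{}\label{bz}
Let a finite group $Q$ act on a closed manifold $W'$ and on a flat bundle $\mathcal F$ over it. Assume that for every $q\in Q$ all components of the fixed set of $q$ have odd dimension. Choose an invariant Riemannian metric and an invariant metric $h$ on $\mathcal F$. Put $\AT=\frac12\sum_p(-1)^pp\,\zeta_p'(0)$, where $\zeta_p$ is the zeta function of the Laplacian on invariant $p$-forms. Fix bases of the invariant cohomology, and let $R^p$ be their volumes in the $L^2$-metric.

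We use the theorems of Bismut and Zhang \cite[Theorems 0.1 and 0.2]{BZ} in the following form. The number $\AT-\sum_p(-1)^p\log R^p$ is independent of the metrics. It differs from the corresponding number for the invariant Thom--Smale complex of a suitable invariant Morse function by a sum over $q\in Q$ of two terms. The first is the integral over the fixed set of $q$ of $\tr(q\,h^{-1}\nabla h)$ against an integrable form. The second is a linear combination of the traces of $q$ on the fibers at the critical points fixed by $q$. The form and the coefficients do not depend on $\mathcal F$.

\section{The double of the truncated space}\label{double}

A point $x\in S$ defines norms on $\R^3$ and on its dual. Let $\mathcal Z(x)=\sum_{0\ne v\in\Z^3}|v|_x^{-4}$, let $\mathcal Z^*(x)$ be the same sum over the dual lattice, and put
\[
\rho=\tfrac14\log(\mathcal Z\mathcal Z^*).
\]

\begin{lem}\label{height}
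The function $\rho$ is proper on $X$, and its derivatives of positive order are bounded. Moreover:
\begin{enumerate}
\item[1)] There is $\rho_0$ such that $|\nabla\rho|\gg1$ on $\{\rho\ge\rho_0\}$.
\item[2)] $\vol(\Gamma\bs\{\rho\ge T\})\ll Te^{-2T}$ for $T\ge1$.
\item[3)] If $\gamma\in\Gamma$ has infinite order, then $d(x,\gamma x)\gg e^{-\rho(x)}$.
\item[4)] If $\gamma\ne1$ has finite order, then $S^\gamma$ has dimension $1$ or $3$. The quotient of $S^\gamma\cap\{\rho\le T\}$ by the centralizer of $\gamma$ has volume $O(T)$.
\end{enumerate}
\end{lem}

\begin{proof}
Each derivative of $|v|_x^{-4}$ is $O(|v|_x^{-4})$, so the derivatives of $\rho$ are bounded. Let $x$ lie in a Siegel set. Then $|v|_x^2\asymp\sum a_i^2v_i^2$, where $a_1\ll a_2\ll a_3$ and $a_1a_2a_3=1$. Hence $\mathcal Z\asymp a_1^{-4}$, $\mathcal Z^*\asymp a_3^4$ and $e^\rho\asymp a_3/a_1$. The volume has density $(a_1/a_3)^2$ in logarithmic coordinates. This gives properness and 2).

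For 1) we may assume by duality that $a_2/a_1$ is large. Multiply lengths along $e_1$ by $e^{-2s}$, and lengths orthogonal to $e_1$ by $e^s$. The vectors outside $\Z e_1$ contribute $O(a_1^{-1}a_2^{-3})=o(\mathcal Z)$ to $\mathcal Z$. The covectors which do not vanish on $e_1$ contribute $O(a_1^2a_2a_3)=o(\mathcal Z^*)$ to $\mathcal Z^*$. So $\partial_s\rho=3+o(1)$.

For 3), let $x=gK$ and suppose that $\delta=d(x,\gamma x)$ is small. The characteristic polynomial of $\gamma$ is integral and close to that of a rotation, so it is that of a rotation. Thus $\gamma^{12}\ne1$ is unipotent. A unipotent matrix within $O(\delta)$ of $K$ is within $O(\delta)$ of $1$. On the other hand $\gamma^{12}-1$ is a nonzero integral matrix, so $\|g^{-1}(\gamma^{12}-1)g\|\gg a_1/a_3$.

In 4), $S^\gamma$ is $\bH^2\times\R$ if $\gamma^2=1$, and it is $\R$ otherwise. In the first case the centralizer acts on $\bH^2$ with finite covolume. As coordinate $s$ on $\R$ take the logarithm of the length of a primitive vector fixed by $\gamma$. A primitive fixed covector has length $\asymp e^{-s}$, so $\rho\ge|s|-O(1)$.
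\end{proof}

Fix a large $T_0\ge\rho_0+10$. For $T\ge T_0$ let
\[
\tW_T=\{(x,y)\in S\times\R:\ \rho(x)+y^2=T\},\qquad W_T=\Gamma\bs\tW_T .
\]
Thus $\tW_T$ is the double of $\{\rho\le T\}$. Let $\pr\colon\tW_T\to S$ be the projection. We use the metric $\pr^*g_S+\psi(y)dy^2$, where $\psi\ge0$ is smooth, equals $1$ near $0$, and is supported in $[-1,1]$. By Lemma \ref{height}, $\tW_T$ has bounded geometry and $\pr$ has bounded derivatives, uniformly in $T$. On $\{|y|\ge1\}$ the map $\pr$ is a local isometry. The gradient flow of $\rho$ shows that the level sets near $\rho=T$ have area $O(Te^{-2T})$ in $X$. Hence
\begin{equation}\label{collar}
\vol\{z\in W_T:|y|\le\delta\}\ll\delta\,Te^{-2T},\qquad0<\delta\le2 .
\end{equation}

We give the flat bundle $\tW_T\times V$ the norm $|\cdot|_{\pr(z)}$. Let $\Delta$ be the Laplacian on $\Gamma$-invariant $V$-valued forms. These are the forms on the closed manifold $\Gamma(3)\bs\tW_T$ which are invariant under $\Gamma/\Gamma(3)$. By Lemma \ref{height} we are in the situation of \ref{bz}. We write $\AT(W_T)$ for the analytic torsion.

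Put $\tilde\rho=\rho+y^2$. The vector field $\nabla\tilde\rho/|\nabla\tilde\rho|^2$ and its derivative are bounded on $\{\tilde\rho\ge T_0\}$. Its flow gives an equivariant diffeomorphism $\tW_{T_0}\to\tW_T$, which is $e^{O(T)}$-bi-Lipschitz and moves points by $O(T)$. It therefore changes $L^2$-norms of $V$-valued forms by a factor $e^{O(mT)}$.

We fix a small $\varepsilon>0$ and define $T$ by
\begin{equation}\label{choice}
e^{-T}=m^{-1/2+\varepsilon}.
\end{equation}
Then $e^{O(mT)}$ is moderate, and $Te^{-2T}\ll m^{-1+3\varepsilon}$. In exponents of the form $C\varepsilon$ the constant $C$ is absolute.

\section{The number of small eigenvalues}\label{count}

Pull back the principal bundle $G\to S$, with its canonical connection, to $\tW_T$. Regard $\omega=d\pr$ as a $\pg$-valued $1$-form. The flat connection equals $\nabla+\tau(\omega)$, where $\nabla$ is the induced metric connection. For an orthonormal frame $e_i$ put $c_i=e^i\wedge-\,\iota_{e_i}$ and $\hat c_i=e^i\wedge+\,\iota_{e_i}$. Squaring $d+d^*=\sum_i(c_i\nabla_{e_i}+\hat c_i\tau(\omega(e_i)))$ gives
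\begin{equation}\label{weitz}
\Delta=\nabla^*\nabla+\Phi+\mathcal R,\qquad\Phi=\sum_i\tau(\omega(e_i))^2\ge0 .
\end{equation}
Here $\mathcal R$ is a sum of terms of two kinds, with uniformly bounded coefficients. Those of the first kind are monomials of degree at most $4$ in the $c_i,\hat c_i$. Those of the second kind are monomials of degree $2$ tensored with $\tau(J)$, where $J$ runs through a fixed basis of $\mathfrak{sl}_3(\R)$. In particular $\|\mathcal R\|\ll m$. The same formula holds on $S$.

The next lemma is a quantitative form of the nondegeneracy condition of \cite{BMZ}. The second estimate shows how it fails at the fold.

\begin{lem}\label{potential}
We have $\Phi\ge cm^2\min(1,y^2)-Cm$ on $\tW_T$, and $\Phi\ge cm^2$ on $S$. There is $\alpha=\alpha(\kappa)>0$ such that for $|y|\le1$ and $m^{-2}\le t\le m^{-1}$,
\[
\tr e^{-t\Phi}\ll r\,(m\sqrt t)^{-2-\alpha}e^{-ctm^2y^2}.
\]
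\end{lem}

\begin{proof}
Let $v$ be a unit highest weight vector, and let $\lambda$ be the highest weight, viewed as a diagonal matrix of trace zero. For $u\in U$ let $p_u$ be the orthogonal projection of $V\otimes\C$ onto the line of $\tau(u)v$, and put $\theta(u)=\operatorname{Re}(u\lambda u^{-1})\in\pg$. For $J\in\pg$ with $|J|\le1$ we have
\[
\tau(J)\tau(u)v=\langle\theta(u),J\rangle\,\tau(u)v+\sum_{i>j}O(1)\,\tau(u)\tau(E_{ij})v ,
\]
and $|\tau(E_{ij})v|^2\le m$. By the Schur orthogonality relations, $r\int_Up_u\,du=1$ and
\[
r\int_U\langle\theta(u),J\rangle^2p_u\,du\le2\tau(J)^2+Cm .
\]
Put $q(u)=\frac12\sum_i\langle\theta(u),\omega(e_i)\rangle^2$. We obtain
\begin{equation}\label{lieb}
\Phi\ge r\int_Uq(u)p_u\,du-Cm,\qquad\tr e^{-t\Phi}\ll r\int_Ue^{-tq(u)}du .
\end{equation}
The second inequality follows from the first by Jensen's inequality. This is the Berezin--Lieb inequality \cite{Li}.

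If $\theta(u)=0$, then $u\lambda u^{-1}$ is antisymmetric, so its spectrum is symmetric and $a=b$. By \eqref{cone} and compactness, $|\theta(u)|\asymp m$. Let $\theta^\perp$ be the component of $\theta$ orthogonal to $\nabla\rho$. For $|y|\le1$ there is a frame in which four of the $\omega(e_i)$ form an orthonormal basis of $\ker d\rho$, while the fifth is a multiple of $\nabla\rho$ of length $\asymp|y|$. Hence $q\gg|\theta^\perp|^2+m^2y^2$. For $|y|\ge1$, and on $S$, we have $q\gg m^2$. This proves the first assertions. For the last one it suffices to show that
\begin{equation}\label{tube}
\operatorname{meas}\{u:|\theta^\perp(u)|\le\delta m\}\ll\delta^{2+\alpha},
\end{equation}
uniformly in the direction of $\nabla\rho$.

Let $\theta_1,\theta_2,\theta_3$ be the eigenvalues of $\theta(u)/m$, and let $g(u)$ be the smallest of their three distances. The other two distances are $\asymp1$. We have $\theta(ku)=k\theta(u)k^{-1}$ for $k\in K$. If $k$ moves $\theta(u)/m$ by $O(\delta)$, then in an eigenbasis $k_{ij}=O(\delta/|\theta_i-\theta_j|)$ for $i\ne j$. So the set in \eqref{tube} has relative measure $O(\delta^2\min(1,\delta/g(u)))$ in the coset $Ku$.

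Now $g(u)^2$ is comparable to the discriminant of $\theta(u)/m$. This is a polynomial function of bounded degree on $U$. It does not vanish identically. For regular $\lambda$ take $u=1$. For singular $\lambda$ note that $\operatorname{Re}(zz^*)=\diag(2,1,0)$ for $z=(\sqrt2,i,0)^{\mathsf T}$. Since $\lambda/m$ ranges over a compact set, the order of vanishing of these polynomials is uniformly bounded. The usual sublevel estimate gives $\operatorname{meas}\{g\le\sqrt\delta\}\ll\delta^\alpha$ for some $0<\alpha\le1/2$. This proves \eqref{tube}.
\end{proof}

Put $t_0=m^{-17/8}$ and $t_1=m^{-9/8}$. Let $\mathcal N$ be the number of eigenvalues of $\Delta$ on $W_T$ which are at most $1$.

\begin{prop}\label{heatbound}
We have $\mathcal N\ll r\,m^{-\alpha/2+3\varepsilon}$ and $\Tr e^{-t_1\Delta}\ll r\,m^{1/2+3\varepsilon}$.
\end{prop}

\begin{proof}
It suffices to bound the heat trace on $\Gamma(3)\bs\tW_T$. Let $t_1\le t\le1/m$. By Lemma \ref{height} and \eqref{choice}, the injectivity radius of this manifold is $\gg\sqrt t$. Its scalar heat kernel is therefore $O(t^{-5/2})$. By Kato's inequality, so is the norm of the kernel of $e^{-t\nabla^*\nabla}$. From \eqref{weitz}, the Golden--Thompson inequality, Lemma \ref{potential} and \eqref{collar} we get
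\[
\Tr e^{-t\Delta}\ll t^{-5/2}\int_{W_T}\tr e^{-t\Phi}\ll t^{-5/2}\,r\,(m\sqrt t)^{-3-\alpha}m^{-1+3\varepsilon}
=r\,(mt)^{-4}(m\sqrt t)^{-\alpha}m^{3\varepsilon}.
\]
Now take $t=1/m$ and $t=t_1$.
\end{proof}

\section{The analytic torsion of the double}\label{analytic}

Let $\mathsf N$ act on $p$-forms by multiplication by $p$, and let $\str$ denote the supertrace. Let $H_t$ be the heat kernel on $\tW_T$. Put
\begin{equation}\label{theta}
\Theta(t)=\sum_p(-1)^pp\Tr e^{-t\Delta_p}=\int_{W_T}\sum_{\gamma\in\Gamma}\str\big(\mathsf N H_t(z,\gamma z)\gamma\big)\,dz .
\end{equation}
Let $k_t$ be the value of $\str(\mathsf N H_t(x,x))$ for the heat kernel of $S$. We shall compare $\Theta(t)$ with $2\vol(X)k_t$. For the elements of finite order we need a bound for the character of $\tau$.

\begin{lem}\label{character}
Let $\gamma\ne1$ have finite order, and let $u\in U$ be sufficiently close to a conjugate of $\gamma$ in $K$. Then the derivatives of order $n$ of $\tr\tau$ at $u$ are $O_n(m^{n+1})$.
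\end{lem}

\begin{proof}
Let $g\in\SL(3,\C)$ be within $1/m$ of $u$. Its eigenvalues have modulus $1+O(1/m)$, and one of them, say $x_3$, stays away from $x_1$ and $x_2$. By Weyl's formula, $(x_1-x_3)(x_2-x_3)\tr\tau(g)$ is an alternating sum of three characters of $\GL(2)\times\GL(1)$, each of dimension and degree $O(m)$. So $\tr\tau(g)=O(m)$. Cauchy's estimate gives the lemma.
\end{proof}

The next proof uses the cancellation mechanism of the local index theorem, in the probabilistic form of Bismut \cite{Bi}.

\begin{lem}\label{pointwise}
Let $t_0\le t\le t_1$ and $s=m^\varepsilon\sqrt t$. Let $\gamma\in\Gamma$ have finite order, and put $d_\gamma=\dim S^\gamma$. Put $r_1=r$, and $r_\gamma=m$ for $\gamma\ne1$. If $d(z,\gamma z)\le s$, then
\[
\str\big(\mathsf N H_t(z,\gamma z)\gamma\big)\ll t^{-5/2}(tm+s)^{d_\gamma-1}r_\gamma .
\]
The bound for $\gamma=1$ also holds for $k_t$.
\end{lem}

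\begin{proof}
The center of mass $z_0$ of the orbit $\langle\gamma\rangle z$ is a fixed point at distance $O(s)$ from $z$. Trivialize the frame bundle and the $K$-bundle by radial parallel transport from $z_0$. Then $\gamma$ acts by a constant matrix $\gamma_\Lambda\otimes\tau(k_\gamma)$, where $k_\gamma\in K$ is conjugate to $\gamma$.

By the Feynman--Kac formula, $H_t(z,\gamma z)$ is an integral over Brownian paths from $z$ to $\gamma z$, of total mass $O(t^{-5/2})$. The integrand is the parallel transport combined with the time-ordered exponential of $-(\Phi+\mathcal R)$. Its norm is $O(1)$. We may discard the paths which leave the ball of radius $Cs$ about $z_0$, and those along which the parallel transport in one of the two principal bundles moves further than $Cs$ from the identity. Indeed, the path and these transports solve stochastic differential equations with bounded coefficients. The exponential martingale inequality, applied to the two halves of the path, bounds the discarded mass by $O(t^{-5/2}e^{-cs^2/t})$. This is negligible.

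Expand the exponential in powers of $\mathcal R$. Since $t\|\mathcal R\|\ll m^{-1/8}$, we need only consider boundedly many terms. Take a term with $n=n'+n''$ insertions, of which $n'$ are of the first kind and $n''$ are of the second kind. It is an integral, over a simplex of volume at most $t^n$, of bounded multiples of products
\begin{equation}\label{product}
\str(\mathsf N P_0C_1P_1\cdots C_nP_n\gamma_\Lambda)\cdot\tr\big(Q_0J_1Q_1\cdots J_nQ_n\tau(k_\gamma)\big).
\end{equation}
Here $C_i\otimes J_i$ are the inserted terms. The $P_i$ are the parallel transports of forms between consecutive insertions, and the $Q_i$ are the parallel transports in $V$ damped by $\Phi$.

The supertrace of a Clifford monomial vanishes unless it contains all ten generators. The element $\gamma_\Lambda$ involves none of the $2d_\gamma$ generators tangent to the fixed set. The operator $\mathsf N$ has degree at most $2$. Each $P_i$ is the exponential of an element of degree $2$ and size $O(s)$. So the first factor in \eqref{product} is $O(s^{e})$, where $e=\max(0,d_\gamma-1-2n'-n'')$.

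The $Q_i$ are contractions, so the second factor is $O(m^{n''}r)$. For $\gamma\ne1$ we can do better. We have $-\Phi=\sum_j\tau(\sqrt{-1}\,\omega(e_j))^2$, and $\sqrt{-1}\,\omega(e_j)$ lies in the Lie algebra of $U$. Add independent Brownian noise in these five directions to the equation of parallel transport. By It\^o's formula, $Q_i$ is the expectation of $\tau(u_i)$, where $u_i\in U$ is the solution over the $i$-th interval. Given the path, the $u_i$ are independent. Up to negligible probability they are all within $O(s)$ of $1$. The second factor is then an average of derivatives of order $n''$ of $\tr\tau$ at $u_0\cdots u_nk_\gamma$. By Lemma \ref{character} it is $O(m^{n''}r_\gamma)$.

Since $t\le s^2$, we have $t^{n'}(tm)^{n''}s^e\ll(tm+s)^{d_\gamma-1}$. The lemma follows.
\end{proof}

\begin{prop}\label{supertrace}
For $t_0\le t\le t_1$ we have $\Theta(t)=2\vol(X)k_t+O(r\,m^{7/8+C\varepsilon})$.
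\end{prop}

\begin{proof}
The number of $\gamma$ with $d(z,\gamma z)\le D$ is $O(m^Ce^{CD})$. By the Gaussian bound for $H_t$, the terms of \eqref{theta} with $d(z,\gamma z)>s$ have negligible sum. Since $s=o(e^{-T})$, the remaining $\gamma$ have finite order.

There are finitely many conjugacy classes of elements $\gamma\ne1$ of finite order. For each of them, Lemma \ref{height} shows that the set $\{d(z,\gamma z)\le s\}$ has volume $O(Ts^{5-d_\gamma})$ modulo the centralizer. By Lemma \ref{pointwise}, these classes contribute
\[
\ll m^{C\varepsilon}(t^{1/2}m^3+t^{-1/2}m)\ll m^{39/16+C\varepsilon}\ll r\,m^{1/2}.
\]

Now let $\gamma=1$. On $\{|y|\ge2\}$ the integrand equals $k_t$ up to a negligible error. On $\{m^{2\varepsilon}/(m\sqrt t)\le|y|\le2\}$ it is negligible, by the Feynman--Kac formula and the lower bound for $\Phi$. By \eqref{collar} and Lemma \ref{pointwise}, the rest of $W_T$ contributes
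\[
\ll m^{C\varepsilon}\,r\,t^{-5/2}(t^4m^4+t^2)\,m^{-1}\min\big(1,(m\sqrt t)^{-1}\big)
\ll m^{C\varepsilon}r\,(tm^2+t^{-1/2}m^{-1}).
\]
This is $O(r\,m^{7/8+C\varepsilon})$. Finally, the volume of $\{|y|\ge2\}$ is $2\vol(X)+O(m^{-1+3\varepsilon})$. The quantity $k_t$ is negligible for $t\ge m^{-2+\varepsilon}$, and for the other $t$ it is $O(m^{C\varepsilon}t_0^{-1/2}r)$ by Lemma \ref{pointwise}. So the error in the volume contributes $O(r\,m^{1/16+C\varepsilon})$.
\end{proof}

The $L^2$-torsion per unit volume is
\[
\AT^{(2)}=\frac12\frac{d}{d\sigma}\Big(\frac1{\Gamma(\sigma)}\int_0^\infty k_t\,t^{\sigma-1}dt\Big)\Big|_{\sigma=0}.
\]

\begin{prop}\label{anator}
Let $\mu$ run over the eigenvalues of $\Delta$ on $W_T$. Then
\[
\AT(W_T)=2\vol(X)\AT^{(2)}+O\Big(r\,m^{7/8+C\varepsilon}+\sum_{0<\mu<1}\log(1/\mu)\Big).
\]
\end{prop}

\begin{proof}
Write $\AT(W_T)$ as a Mellin transform of $\Theta(t)-\Theta(\infty)$, and split the integrals at $t_0$ and $t_1$. The range $t\ge t_1$ and the zero eigenvalues contribute
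\[
O\Big(\log m\cdot\Tr e^{-t_1\Delta}+\sum_{0<\mu<1}\log(1/\mu)\Big)
\]
to $\AT(W_T)$. To this we apply Proposition \ref{heatbound}. The same range makes a negligible contribution to $\AT^{(2)}$, by Lemma \ref{potential}. The range $[t_0,t_1]$ is covered by Proposition \ref{supertrace}.

It remains to bound the finite part of $\int_0^{t_0}\Xi(t)\,dt/t$, where $\Xi(t)=\Theta(t)-2\vol(X)k_t$. Multiply the metric by $m^2$. Then $\Gamma(3)\bs\tW_T$ has uniformly bounded geometry, and the coefficients of $m^{-2}\Delta$ are uniformly bounded in operator norm, together with their derivatives. So the equivariant heat expansion is uniform. For every $n$ and $t\le m^{-2}$ we have
\[
\Xi(t)=\sum_{j<n}a_jt^{j-5/2}+O_n\big(m^C(tm^2)^{n-5/2}\big),
\]
with $C$ independent of $n$. Only these powers occur, since the fixed sets have odd dimension. Choose $n$ so large that the remainder is $O(t/t_0)$ for $t\le2t_0$. By Proposition \ref{supertrace}, the finite sum is $O(r\,m^{7/8+C\varepsilon})$ on $[t_0,2t_0]$. All norms on the space of polynomials of degree less than $n$ are equivalent, so each $a_jt_0^{j-5/2}$ satisfies the same bound. The finite part equals $\sum_ja_jt_0^{j-5/2}/(j-5/2)+O(1)$, and the proposition follows.
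\end{proof}

\section{The $L^2$-torsion}\label{ltwo}

\begin{prop}\label{constant}
We have $\vol(X)\AT^{(2)}=\mathcal C(a,b)$.
\end{prop}

\begin{proof}
The Plancherel formula and Kostant's theorem give
\begin{equation}\label{planch}
k_t=c_0\sum_{j=0}^2(-1)^j\int_\R e^{-t(\nu^2+y_j^2)/6}\,n_j(n_j^2+\nu^2)\,d\nu ,
\end{equation}
see \cite[\S5]{BV} or \cite[\S6]{MP1}. Here $(n_j,y_j)$ equals $(A,A+2B)$, $(A+B,A-B)$ and $(B,2A+B)$ for $j=0,1,2$. The formula holds for all $\tau$, with $c_0$ independent of $\tau$.

To find $c_0$, take $\tau$ trivial. Then \eqref{planch} gives $k_t\sim-15c_0\sqrt{6\pi/t}$ as $t\to0$. The coefficient of $t^{-1/2}$ is quadratic in the curvature, so it is the same on the compact dual $S_d=U/K$. Let $\pi_{p,q}$ be the representation of $U$ with highest weight $(p-1)\omega_1+(q-1)\omega_2$. Weyl's integration formula on $K$ gives
\[
\sum_j(-1)^jj\dim(\pi_{p,q}\otimes\Lambda^j\pg)^K=-2\delta_{p,1}+\delta_{p,2}-2\delta_{q,1}+\delta_{q,2}-\delta_{p+q,2}.
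\]
With $y=2p+q$, the dimension of $\pi_{p,q}$ is $q(y^2-q^2)/8$ and its Casimir eigenvalue is $(y^2+3q^2-12)/6$. By Poisson summation, the weighted heat trace of $S_d$ equals
\[
-\frac18\int_\R\big((y^2-1)e^{3t/2}-(y^2-4)\big)e^{-ty^2/6}dy+O(1)=-\frac{15}{16}\sqrt{6\pi/t}+O(1).
\]
Hence $c_0=1/(16\vol(S_d))$. Taking the Mellin transform of \eqref{planch}, we get
\[
\AT^{(2)}=-\pi c_0\sum_j(-1)^j\int_0^{y_j}n_j(n_j^2-u^2)\,du=\frac{\pi\,B(4A^3+6A^2B-B^3)}{12\vol(S_d)}.
\]
For the volume form defined by a Chevalley basis we have $\vol(\Gamma\bs G)=\zeta(2)\zeta(3)$ and $\vol(U)=16\pi^5$, by \cite{Si} and \cite{Ma}. So $\vol(X)/\vol(S_d)=\zeta(3)/(96\pi^3)$.
\end{proof}

\noindent{\it Remark.} For $b=0$ we find $\AT^{(2)}\sim\frac{2\pi}{3}mr/\vol(S_d)$, whereas \cite{MP1} states the factor $\frac{4\pi}{9}$. This is why we have determined $c_0$ directly.

\section{Proof of Theorem \ref{rtorsion}}\label{proofrt}

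Let $Y=\{\rho\le T_0\}\subset S$. By Lemma \ref{height} it is a cocompact deformation retract of $S$. Fix an invariant smooth triangulation of $S$ in which $Y$ is a subcomplex, and let $P$ be the chain complex of $Y$. By \ref{complexes} and Corollary \ref{consequence} below, it suffices to prove the theorem for this $P$.

The next proposition uses unipotent subgroups to shrink the boundary. In this respect it resembles the rebuilding method of \cite{ABFG}, with the kernel of a unipotent operator in the role of a long circle.

\begin{prop}\label{small}
The complex $C(P,V)$ is a retract of a complex $D_0$ which is spanned by moderate lattices of rank $O(r/m)$. The differential of $D_0$ and the chain map $D_0\to C(P,V)$ are moderate.
\end{prop}

\begin{proof}
We first show that $C(P,V)$ is a retract of the chain complex of $\partial Y$. Let $\mathcal W$ be the Whitney map from cochains to forms, defined by a smooth invariant partition of unity subordinate to the open stars. Let $\mathcal I$ be integration over simplices, so that $\mathcal I\mathcal W=1$ \cite{Wh}. For an invariant $V^*$-valued cochain $\phi$ of $(Y,\partial Y)$, the form $\mathcal W\phi$ has compact support on $X$. By \eqref{weitz} and Lemma \ref{potential}, the Laplacian on $L^2$-forms on $X$ is at least $cm^2$. Put $\mathcal G=d^*\Delta^{-1}$. Then $1=d\mathcal G+\mathcal Gd$. So $\mathcal I\mathcal G\mathcal W$ is a null-homotopy of the inclusion of relative cochains into cochains of $Y$. By local elliptic estimates its norm is $e^{O(m)}$. Dualize, and lift the homotopy to an endomorphism $h$ of $C(P,V)$. Then $1-\partial h-h\partial$ takes values in the chains of $\partial Y$, as required.

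Next we map $\partial Y$ to the Tits building $\mathcal T$, whose vertices are the rational lines and planes. Let $\ell$ be a line with primitive generator $e$. Let $\Omega_\ell$ be the set of $x$ for which every nonzero vector in the projection of $\Z^3$ orthogonal to $e$ is longer than $2|e|_x$. For such $x$ the shortest vectors are $\pm e$, and $|e|_x<1$ by Hermite's inequality. For a plane $\Pi$ define $\Omega_\Pi$ in the same way, using the dual lattice. Distinct sets of the same type are disjoint. If $\Omega_\ell$ meets $\Omega_\Pi$, then the pairing of the two generators is an integer of modulus less than one, so $\ell\subset\Pi$. As $T_0$ is large, these sets cover $\partial Y$. An invariant partition of unity gives a $\Gamma$-map $\partial Y\to\mathcal T$.

Put $\Gamma'=\Gamma(3)$. The stabilizer in $\Gamma'$ of a simplex of $\mathcal T$ has a subnormal series with finitely generated free quotients. It begins with a group $\langle u\rangle$, where $u$ is conjugate in $\Gamma$ to $\exp(3E_{13})$. If $\Lambda/\Lambda_1$ is free of rank $n$, there is an exact sequence
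\[
0\to\Q[\Gamma'/\Lambda_1]^n\to\Q[\Gamma'/\Lambda_1]\to\Q[\Gamma'/\Lambda]\to0 .
\]
By taking mapping cones we get a finite free $\Q\Gamma'$-complex $D$ which is quasi-isomorphic to the chain complex of $\mathcal T$. It has a finite filtration whose quotients are shifts of complexes $u-1\colon\Q\Gamma'\to\Q\Gamma'$. Since $P\otimes\Q$ is a projective resolution of $\Q$, the inclusion of the chains of $\partial Y$ into $P\otimes\Q$ factors through $D$ up to homotopy over $\Q\Gamma'$. Using the transfer, we conclude that $C(P,V)$ is a retract of $D\otimes_{\Gamma'}V$. The map $D\otimes_{\Gamma'}V\to C(P,V)$ is induced by a fixed rational map.

By Lemma \ref{unip}, each complex $u-1\colon V\to V$ retracts, through moderate maps, onto a complex of rank $O(r/m)$ with zero differential. The rest of the differential of $D\otimes_{\Gamma'}V$ is moderate and lowers the filtration. The homological perturbation lemma now produces $D_0$. Its formulas involve boundedly many sums and products, so all resulting maps are moderate.
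\end{proof}

\begin{corollary}\label{consequence}
The complex $C(P,V)$ is tame, its Betti numbers are $O(r/m)$, and $\log R_j\le Cr\log m$ for all $j$.
\end{corollary}

\begin{proof}
The bound for the Betti numbers is clear. Make the differential of $D_0$ integral by a moderate factor. For a map of lattices $\partial\colon L\to L'$ we have
\[
{\det}'\partial\cdot\covol(L)=\covol(\ker\partial)\cdot\covol(\partial L).
\]
The ranks are $O(r/m)$ and the singular values are moderate. So this identity gives ${\det}'\partial\ge e^{-O(r\log m)}$ and $\covol(\ker\partial)\le e^{O(r\log m)}$. The first inequality shows that $D_0$ is tame, and hence so is $C(P,V)$.

By Minkowski's second theorem, $\ker\partial\otimes\Q$ has a basis of lattice vectors whose lengths have product at most $e^{O(r\log m)}$. The same holds for any subset of the basis, since the inverse lengths are moderate. A moderate multiple of a suitable subset maps to integral cycles which form a basis of $H_j(\Gamma,V)$. Hadamard's inequality gives the bound for $R_j$.
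\end{proof}

We can now finish the proof. Let $P_W$ be the chain complex of an invariant smooth triangulation of $\tW_{T_0}$. Decomposing under the reflection $y\mapsto-y$, we see that over $\Q\Gamma$ it is homotopy equivalent to the sum of $P$ and the chain complex of $(Y,\partial Y)$. By Lefschetz duality the latter is homotopy equivalent to $\Hom_{\Q\Gamma}(P_{5-*},\Q\Gamma)$. Thus $C(P_W,V^*)$ is homotopy equivalent, by maps of norm $e^{O(m)}$, to the sum of $C(P,V^*)$ and the dual of $C(P,V)$. It is therefore tame, and its Betti numbers are $O(r/m)$. The regrading $j\mapsto5-j$ preserves $\RT$. By \ref{complexes} and the automorphism $g\mapsto g^{-\mathsf T}$ we get
\begin{equation}\label{twice}
\RT(P_W,V^*)=2\RT(P,V)+O(r\log m).
\end{equation}
The same holds for any fixed invariant Thom--Smale complex of $\tW_{T_0}$, since it is cellular and homotopy equivalent to $P_W$ over $\Q\Gamma$.

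On $\tW_{T_0}$ the operator $\mathcal W\mathcal I$ on scalar forms is homotopic to the identity. The \v Cech--de Rham argument gives a fixed equivariant homotopy which is continuous in the $C^\infty$-topology and enlarges supports by a bounded amount. Apply it to $V$-valued forms. On the span of the eigenforms with eigenvalue at most $1$, each $C^n$-norm is at most $m^{O(1)}$ times the $L^2$-norm. So this span is a retract of the dual of $C(P_W,V^*)$, and it is tame. For the same reason, the $L^2$-norm and the combinatorial norms on cohomology differ by moderate factors.

Passing from $T_0$ to $T$ changes $L^2$-norms by moderate factors. Hence it changes the norms on cohomology by moderate factors. By the min--max principle on forms modulo closed forms \cite{Do}, it does the same to the ordered nonzero singular values of $d$. By \eqref{tamesum}, the eigenvalues on $W_T$ satisfy
\begin{equation}\label{smallsum}
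\sum_{0<\mu<1}\log(1/\mu)\ll(\mathcal Nm+r)\log m .
\end{equation}
Moreover, the logarithms of the volumes $R^p$ taken on $W_T$ and on the Thom--Smale complex differ by $O(r\log m)$.

Apply the comparison formula of \ref{bz} on $W_{T_0}$. The form $\tr(q\,h^{-1}\nabla h)$ is a constant multiple of $\tr(\tau(k_\gamma)\tau(\omega))$. It vanishes for $q=1$, and otherwise it is $O(m^2)$ by Lemma \ref{character}. So both correction terms are $O(r)$. Using the independence of the metrics and \eqref{twice}, we obtain
\[
\AT(W_T)=2\RT(P,V)+O(r\log m).
\]
We combine this with \eqref{smallsum} and Propositions \ref{heatbound}, \ref{anator} and \ref{constant}. The result is
\[
\RT(P,V)=\mathcal C(a,b)+O\big(r\,m^{7/8+C\varepsilon}+r\,m^{1-\alpha/2+4\varepsilon}\big).
\]
For small $\varepsilon$ this is Theorem \ref{rtorsion}.\qed

\section{Modular symbols and regulators}\label{regul}

Put $k=m+3$. Let $\mathcal E$ be the set of normalized cuspidal Hecke eigenforms of weight $k$ for $\SL(2,\Z)$. If $m$ is odd and $ab=0$, add to it the Eisenstein series of weight $k$ with first Fourier coefficient $1$. Thus $\mathcal E$ is empty for even $m$. Since $a\ne b$, the computation of Bajpai, Harder, Horozov and Moya Giusti \cite{BHHM} gives
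\begin{equation}\label{betti}
H^j(\Gamma,V)=0\quad(j\ne2,3),\qquad\dim H^2(\Gamma,V)=\#\mathcal E .
\end{equation}

\begin{prop}\label{cocycles}
The space $H^2(\Gamma,V)$ is spanned by cocycles in $\Hom_\Gamma(P_2,M)$ of moderate norm.
\end{prop}

\begin{proof}
We may assume that $m$ is odd and, by symmetry, that $a<b$. Extend $\tau$ to $\GL(3)$ with highest weight $(a,0,-b)$. The vectors fixed by the upper left $\SL(2)$ form a line of weight $(0,0,a-b)$. The projection onto it is moderate, so it contains a vector $0\neq w\in M$ of moderate length.

Let $Z\subset S$ be the set of $x$ for which $e_3$ is orthogonal to $e_1$ and $e_2$. It has codimension two. Its stabilizer $\Gamma_Z$ consists of the matrices $\diag(h,\det h)$ with $h\in\GL(2,\Z)$. Such a matrix multiplies both $w$ and the coorientation of $Z$ by $\det h$. Let $\mathcal M_n$ be the set of integral $3\times3$ matrices of determinant $n$. Put
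\[
z_n=\sum_{g\in\mathcal M_n/\Gamma_Z}gZ\otimes gw,\qquad1\le n\le2k .
\]

If $x\in gZ$, then $|ge_3|_x\,|ge_1\wedge ge_2|_x=n$. So if $gZ$ meets a fixed compact set, the coset of $g$ has a representative with entries $O(n)$. There are $n^{O(1)}$ such cosets, and for them $gw$ has moderate length. The Smith normal form shows that $n^bgw\in M$. In particular $z_n$ is a closed invariant current of degree two. View $S$ as the projectivized cone of positive forms, in which each $gZ$ is a linear section. Choose a fixed $\Q\Gamma$-chain map from $P\otimes\Q$ to piecewise linear chains in general position with respect to all the $gZ$. One can construct it first on a free resolution. A linear triangle in general position meets each $gZ$ at most once. Hence a moderate multiple of the class of $z_n$ is represented by an integral cocycle of moderate norm. It remains to show that these classes span.

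Let $\nf=\R E_{12}+\R E_{13}$, with coordinates $\xi_2,\xi_3$, and let $N=\exp\nf$. We have $S=N\times(\bH^2\times\R)$. Let $z$ be a closed invariant current of degree two. Its average over $N(\Z)\bs N$ is a current on $\bH^2\times\R$ with values in $\Lambda^*\nf^*\otimes V$. Project it, equivariantly for the Levi subgroup, to $H^q(\nf,V)$. This gives classes
\[
z^{(q)}\in H^{2-q}\big(\SL(2,\Z),H^q(\nf,V)\big).
\]
By Kostant's theorem \cite{Ko}, the $\GL(1)\times\GL(2)$-modules $H^1(\nf,V)$ and $H^2(\nf,V)$ have highest weights $(-1\,|\,a+1,-b)$ and $(-b-2\,|\,a+1,1)$. So $\SL(2)$ acts on the first by $\Sym^{k-2}$. For a cusp form $f\in\mathcal E$, let $\phi_f(z)$ be the Eichler--Shimura pairing of $z^{(1)}$ with $f$. If $a=0$, then $H^2(\nf,V)$ is a line, and for the Eisenstein series $f$ we put $\phi_f(z)=z^{(2)}$.

We have $z_n=\sum_{g\in\mathcal M_n/\Gamma}gz_1$. Take block upper triangular representatives with diagonal blocks $(d,h)$. Each class of $(d,h)$ occurs $d^2$ times. From the weights above we get
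\[
\phi_f(z_n)=\lambda_f(n)\phi_f(z_1),\qquad\sum_n\lambda_f(n)n^{-s}=\zeta(s-1)L(f,s+b),\qquad f\in\mathcal E.
\]
Thus the matrix $(\lambda_f(n))_{n\le2k}$ has the same rank as the matrix of the Fourier coefficients with $1\le n\le2k$. This rank is $\#\mathcal E$. For cusp forms that follows from the valence formula, and the Eisenstein series can be removed by applying $T_2-1-2^{k-1}$. By \eqref{betti}, it suffices to show that $\phi_f(z_1)\ne0$ for all $f\in\mathcal E$.

We may compute on the set $\Omega_\ell$ of section \ref{proofrt}, with $\ell=\Q e_1$. It is the product of $N$ with the region above a graph in $\bH^2\times\R$. A $\Gamma$-translate of $Z$ consists of the points at which a given splitting $\Z^3=\Z v\oplus\Pi$ is orthogonal. If it meets $\Omega_\ell$, then the shortest vector $e_1$ lies in $\Pi$ or in $\Z v$. Each of the two cases is a single orbit of the stabilizer of $\ell$.

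The first orbit is that of $Z=\{\xi_3=0\}\times i\R_+\times\R$. Up to sign, its average is the sum of the $\mathrm{PSL}(2,\Z)$-translates of $(i\R_+\times\R)\otimes(d\xi_3\otimes w)$. The element $d\xi_3\otimes w$ is closed, since $E_{12}w=0$. If it were exact, it would be the coboundary of a nonzero vector of weight $(-1,0,a-b+1)$ killed by $E_{12}$. That would be a highest weight vector of weight $-1$ for $\mathfrak{sl}_2$, which is impossible. So its class is a nonzero weight vector, namely a multiple of $e_2^be_3^{a+1}\in\Sym^{k-2}$.

The second orbit has average $\pm d\xi_2\wedge d\xi_3\otimes w'$, where $w'\neq0$ has weight $(a-b,0,0)$. It contributes only to $z_1^{(2)}$, and the first orbit contributes only to $z_1^{(1)}$.

For a cusp form $f$, it follows that $\phi_f(z_1)$ is a nonzero multiple of $L(f,b+1)$. Since $b+1-k/2=(b-a-1)/2>1$, this value is given by an absolutely convergent Euler product, and it is not zero. If $a=0$, then $w'\notin\nf V$, because the first coordinate of its weight is minimal. So $z_1^{(2)}\ne0$.
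\end{proof}

\begin{corollary}\label{regulator}
We have $\log R_j=O(r\log m)$ for all $j$.
\end{corollary}

\begin{proof}
By Corollary \ref{consequence} and \eqref{betti}, we only need lower bounds for $R_2$ and $R_3$. Apply Proposition \ref{cocycles} to $V^*$ and the dual lattice, and choose a basis among the cocycles. Its pairing with a basis of the free part of $H_2(P,M)$ has a nonzero integral determinant. So $R_2$ times a product of $O(m)$ moderate numbers is at least one.

For $R_3$ we may, by \ref{complexes}, replace $P$ by the chain complex of Soul\'e's three-dimensional retract of $S$ \cite{So}. Then $H_3$ is a sublattice of rank $O(r/m)$ of a moderate lattice, and Minkowski's theorem gives the bound.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

We first bound the torsion in the degrees $j\ne2$. The homology of Soul\'e's complex has no torsion in degrees $j\ge3$. So $\log|H_j(\Gamma,M)_{\tors}|=O(r)$ for each such $j$, by \ref{complexes}. For the low degrees we use a chain of commuting generators, as in \cite{AGN}.

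\begin{lem}\label{low}
For $j=0,1$ we have $\log|H_j(\Gamma,M)|=O(r\log m)$.
\end{lem}

\begin{proof}
Both groups are finite by \eqref{betti}. Let $u_1,\dots,u_6$ be the elementary matrices with indices $12,13,23,21,31,32$. They generate $\Gamma$, and consecutive ones commute. Let $L$ be a moderate integer. By Lemma \ref{unip}, every subquotient $H$ of $M/(u_i-1)M$ or of $M^{u_i}$ satisfies
\begin{equation}\label{modL}
|H/LH|\le e^{O(r\log m)}.
\end{equation}

The operator $m!\log\tau(u_i)$ is $\tau(u_i)-1$ times an integral polynomial in $\tau(u_i)$. A fixed multiple of the Casimir element is an integral polynomial without constant term in the $\log u_i$, and it acts by a nonzero integer of size $O(m^2)$. So $H_0(\Gamma,M)$ is killed by a moderate integer, and \eqref{modL} applies.

For $H=H_1(\Gamma,M)$, choose a finite presentation on the $u_i$ which includes the five commutation relations. It gives a complex $C_2\to C_1=M^6\to M$ with $\partial(x_i)=\sum(u_i-1)x_i$. For $i\ge2$ and $v\in M$, the chain with entry $(u_{i-1}-1)v$ in place $i$ and entry $-(u_i-1)v$ in place $i-1$ is a boundary. Filter $C_1/\partial C_2$ by the images of the first $i$ summands, and give $H$ the induced filtration. The first step is a quotient of $M^{u_1}$. The $i$-th graded piece, for $i\ge2$, is a subquotient of $M/(u_{i-1}-1)M$. Hence $H$ satisfies \eqref{modL}, and so does the order of its $L$-torsion subgroup.

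By Lemma \ref{unip} there are moderate maps $h_i$ such that $1-(u_i-1)h_i$ and $1-h_i(u_i-1)$ factor moderately through moderate lattices of rank $O(r/m)$. Let $x$ be a cycle. Subtract rational boundaries of the above form to reduce $x_6,x_5,\dots,x_2$ in turn. Then use $\partial x=0$ and $h_1$ to reduce $x_1$. This gives an identity $x=\partial hx+gfx$, valid for all cycles. Here $h$, $f$ and $g$ are moderate, and $f$ takes values in the span of a moderate lattice $\Lambda$ of rank $O(r/m)$. After scaling we may assume that $f(C_1)\subset\Lambda$.

The kernel of the induced map $H\to\Lambda/f\partial C_2$ is killed by a denominator of $h$. So it has order $e^{O(r\log m)}$. The lattice $f\partial C_2$ has a sublattice of finite index with a basis of moderate length. By the inequalities of Hadamard and Minkowski, the torsion subgroup of $\Lambda/f\partial C_2$ also has order $e^{O(r\log m)}$.
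\end{proof}

This proves the second assertion of Theorem \ref{main}. We insert it, together with Corollary \ref{regulator}, into \eqref{rtformula}. This gives
\[
\log|H_2(\Gamma,M)_{\tors}|=\RT(P,V)+O(r\log m).
\]
The first assertion now follows from Theorem \ref{rtorsion}.\qed

\begin{thebibliography}{BHHM}

\bibitem[ABFG]{ABFG} M. Ab\'ert, N. Bergeron, M. Fraczyk, D. Gaboriau, {\it On homology torsion growth}, J. Eur. Math. Soc. {\bf 27} (2025), 2293--2357.

\bibitem[AGN]{AGN} M. Ab\'ert, T. Gelander, N. Nikolov, {\it Rank, combinatorial cost, and homology torsion growth in higher rank lattices}, Duke Math. J. {\bf 166} (2017), 2925--2964.

\bibitem[AB]{AB} A. Ash, A. Borel, {\it Generalized modular symbols}, in: Lecture Notes in Math. {\bf 1447}, Springer, 1990, 57--75.

\bibitem[BHHM]{BHHM} J. Bajpai, G. Harder, I. Horozov, M. Moya Giusti, {\it Boundary and Eisenstein cohomology of $\SL_3(\Z)$}, Math. Ann. {\bf 377} (2020), 199--247.

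\bibitem[BSV]{BSV} N. Bergeron, M.H. \c Seng\"un, A. Venkatesh, {\it Torsion homology growth and cycle complexity of arithmetic manifolds}, Duke Math. J. {\bf 165} (2016), 1629--1693.

\bibitem[BV]{BV} N. Bergeron, A. Venkatesh, {\it The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu {\bf 12} (2013), 391--447.

\bibitem[Be]{Be} T. Berland, {\it Asymptotic behaviour of analytic torsion and cohomological torsion for $\Q$-rank $1$ arithmetic groups}, arXiv:2604.22711.

\bibitem[Bi]{Bi} J.-M. Bismut, {\it The Atiyah--Singer theorems: a probabilistic approach, I, II}, J. Funct. Anal. {\bf 57} (1984), 56--99, 329--348.

\bibitem[BMZ]{BMZ} J.-M. Bismut, X. Ma, W. Zhang, {\it Asymptotic torsion and Toeplitz operators}, J. Inst. Math. Jussieu {\bf 16} (2017), 223--349.

\bibitem[BZ]{BZ} J.-M. Bismut, W. Zhang, {\it Milnor and Ray--Singer metrics on the equivariant determinant of a flat vector bundle}, Geom. Funct. Anal. {\bf 4} (1994), 136--212.

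\bibitem[Do]{Do} J. Dodziuk, {\it Eigenvalues of the Laplacian on forms}, Proc. Amer. Math. Soc. {\bf 85} (1982), 437--443.

\bibitem[Ko]{Ko} B. Kostant, {\it Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. {\bf 74} (1961), 329--387.

\bibitem[Li]{Li} E.H. Lieb, {\it The classical limit of quantum spin systems}, Comm. Math. Phys. {\bf 31} (1973), 327--340.

\bibitem[Ma]{Ma} I.G. Macdonald, {\it The volume of a compact Lie group}, Invent. Math. {\bf 56} (1980), 93--95.

\bibitem[MaM]{MaM} S. Marshall, W. M\"uller, {\it On the torsion in the cohomology of arithmetic hyperbolic $3$-manifolds}, Duke Math. J. {\bf 162} (2013), 863--888.

\bibitem[MzM]{MzM} J. Matz, W. M\"uller, {\it Analytic torsion of arithmetic quotients of the symmetric space $\SL(n,\R)/\SO(n)$}, Geom. Funct. Anal. {\bf 27} (2017), 1378--1449.

\bibitem[MFP]{MFP} P. Menal-Ferrer, J. Porti, {\it Higher-dimensional Reidemeister torsion invariants for cusped hyperbolic $3$-manifolds}, J. Topol. {\bf 7} (2014), 69--119.

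\bibitem[Mu]{Mu} W. M\"uller, {\it The asymptotics of the Ray--Singer analytic torsion of hyperbolic $3$-manifolds}, in: Metric and Differential Geometry, Progr. Math. {\bf 297}, Birkh\"auser, 2012, 317--352.

\bibitem[MP1]{MP1} W. M\"uller, J. Pfaff, {\it Analytic torsion and $L^2$-torsion of compact locally symmetric manifolds}, J. Differential Geom. {\bf 95} (2013), 71--119; arXiv:1204.0659.

\bibitem[MP2]{MP2} W. M\"uller, J. Pfaff, {\it On the growth of torsion in the cohomology of arithmetic groups}, Math. Ann. {\bf 359} (2014), 537--555.

\bibitem[MR]{MR} W. M\"uller, F. Rochon, {\it Exponential growth of torsion in the cohomology of arithmetic hyperbolic manifolds}, Math. Z. {\bf 298} (2021); arXiv:1903.06207.

\bibitem[PR]{PR} J. Pfaff, J. Raimbault, {\it The torsion in symmetric powers on congruence subgroups of Bianchi groups}, Trans. Amer. Math. Soc. {\bf 373} (2020), 109--148.

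\bibitem[Si]{Si} C.L. Siegel, {\it A mean value theorem in geometry of numbers}, Ann. of Math. {\bf 46} (1945), 340--347.

\bibitem[So]{So} C. Soul\'e, {\it The cohomology of $\SL_3(\Z)$}, Topology {\bf 17} (1978), 1--22.

\bibitem[Wh]{Wh} H. Whitney, {\it Geometric integration theory}, Princeton University Press, 1957.

\end{thebibliography}
\end{document}
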